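\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Markov Chains Determined by Their $Q$-Matrix]{%
Markov Chains Determined by Their $Q$-Matrix\\
{\small Uniqueness: Instantaneous States}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J27, 60J35, 60J50}
\keywords{Markov chain, $Q$-matrix problem, instantaneous state, entrance law}

\begin{document}

\begin{abstract}
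Let $Q$ be the matrix of transition rates of an honest Markov chain on a countable
set, and suppose that at least one state is instantaneous. Necessary and sufficient
conditions are given for this chain to be the only honest chain with rates $Q$.
There is no restriction on the number of instantaneous states or on the stable part
of $Q$. Together with the classical results for stable chains, this answers the
uniqueness part of Kolmogorov's $Q$-matrix problem.
\end{abstract}

\maketitle

\section{Introduction and Main Result}\label{sect1}

Kolmogorov's $Q$-matrix problem~\cite{Ko51} asks which matrices occur as the
derivative at zero of the transition function of a Markov chain, and when such a
matrix determines the chain. The present article answers the second question for
chains with instantaneous states.

For stable chains the answer goes back to Feller, Doob, Reuter and
Hou~\cite{Fe40,Do45,Re57,Ho74}; accounts can be found in~\cite{An91,HoGu88}.
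Kolmogorov's example with one instantaneous state was studied in~\cite{Re69}, among
other places. Williams~\cite{Wi76} solved the existence problem when all states are
instantaneous. The closest predecessor of our result is the work of Chen and
Renshaw~\cite{ChRe93}, which gives existence and uniqueness criteria for
conservative matrices with exactly one instantaneous state. We know of no earlier
uniqueness criterion for an arbitrary mixture of stable and instantaneous states.

We begin with the definitions. Let $I$ be a countably infinite set. By a
\emph{chain} we mean a transition function $P=(p_{ij}(t))$ on $I$ which is
\emph{standard}, $p_{ii}(0+)=1$, and \emph{honest}, $\sum_jp_{ij}(t)=1$. Its
$Q$-matrix has the finite off-diagonal entries $q_{ij}=p_{ij}'(0)$ and the diagonal
entries $-q_i=p_{ii}'(0)\in[-\infty,0]$, and $P$ is then called a
\emph{$Q$-chain}. The sets of \emph{stable} and of \emph{instantaneous} states are
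\[
    S=\{i: q_i<\infty\},\qquad J=\{i: q_i=\infty\}.
\]
Row $i$ is \emph{conservative} if $\sum_{j\ne i}q_{ij}=q_i$. Honesty has to be
required, because killing at a finite rate in an instantaneous state does not change
$Q$. The prototype of a uniqueness criterion is the following, see~\cite{Re57,An91}.

\begin{theorem}[Feller, Doob, Reuter]
If $J=\emptyset$ and all rows are conservative, then there is exactly one $Q$-chain
if and only if the minimal jump process with rates $Q$ does not explode.
\end{theorem}

Our criterion involves entrance laws and the ways in which the stable part of $Q$
can explode. A \emph{resolvent} is a family $(K_\gl,\,\gl>0)$ of non-negative matrices
with $\gl K_\gl1\le1$ which satisfies the resolvent equation. It is honest if
$\gl K_\gl1=1$, and standard if $\gl K_\gl(i,i)\to1$ as $\gl\to\infty$ for all $i$.
An \emph{entrance law} for $K$ is a family of non-negative summable row vectors with
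\[
    \eta_\gl-\eta_\mu=(\mu-\gl)\,\eta_\gl K_\mu,\qquad \gl,\mu>0.
\]
It \emph{comes from infinity} if $\gl\eta_\gl(j)\to0$ as $\gl\to\infty$ for every
$j$. We write $R_\gl=(r_{ij}(\gl))$ for the resolvent of $P$, and $R^a$ for the
resolvent on $I\setminus\{a\}$ of the chain killed upon reaching $a$.

A \emph{run} is the jump process with rates $Q$, started in $S$ and followed up to
the time $\gs$ at which it leaves $S$ or its jumps accumulate. If the jumps
accumulate at $\gs<\infty$, the run \emph{explodes}. Up to null sets, explosion is a
shift invariant event for the sequence of visited states. Let $\cI$ be the
$\gs$-algebra of its shift invariant subevents, where ``null'' means null for every
starting point in $S$. An explosion in $A\in\cI$ is said to be of \emph{type $A$}.
For $a\in J$ put
\[
    \nu_a(A)=\sum_{j\in S}q_{aj}\,\EE_j(e^{-\gs};A),\qquad A\in\cI.
\]
By exhaustion there is an essentially unique $\Xi_a\in\cI$ such that $\nu_a$ is
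$\gs$-finite off $\Xi_a$ and infinite on every non-null subset of $\Xi_a$. Let
$\Xi_*$ be the set of explosions which belong to no $\Xi_a$. A run \emph{ends in}
$b\in J$ if it jumps to $b$ or explodes in $\Xi_b$. For distinct $a,b\in J$ set
\begin{equation}\label{eq:pi}
    \pi_{ab}=q_{ab}+\sum_{j\in S}q_{aj}\,
        \EE_j\bigl(e^{-\gs};\text{ the run ends in }b\bigr).
\end{equation}
All objects of this paragraph depend on $Q$ only.

Finally, given a $Q$-chain, we call $A\in\cI$ \emph{immediate at $x$} if the chain
started in $x$ almost surely has explosions of type $A$ at arbitrarily small times.
Our main result is

\begin{theorem}\label{thm:main}
Let $P$ be a $Q$-chain, and assume that $J\ne\emptyset$. Then $P$ is the only
$Q$-chain if and only if the following three conditions hold.
\begin{enumerate}
\item[(A)] For no $a\in J$ does $R^a$ have a non-zero entrance law which comes from
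infinity.
\item[(B)] There are a finite set $H\subset J$ and $\delta>0$ such that
$\max_{a\in H}\pi_{ab}\ge\delta$ for all $b\in J\setminus H$.
\item[(C)] Up to a null set, $\Xi_*$ is a finite (possibly empty) union of atoms of
$\cI$, and each of these atoms is immediate at some state.
\end{enumerate}
If one of the conditions fails, there are infinitely many $Q$-chains.
\end{theorem}

Conditions (A) and (C) refer to the given chain. An equivalent criterion in terms of
$Q$ alone is corollary~\ref{cor:Q}. The existence of a $Q$-chain is assumed
throughout and is not addressed here.

Condition (B) is the negation of an analogue of Williams' safety
condition~\cite{Wi76}. Condition (B) and the finiteness requirement in (C) account
for a kind of non-uniqueness which only appears when infinitely many parts of the
chain are modified together. For instance, Kolmogorov's example is determined by its
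$Q$-matrix, but a disjoint union of infinitely many copies of it is not. If the
example is nested into itself, uniqueness holds at depth two and fails at depth three.

In section~\ref{sect2} we construct new $Q$-chains from a given one. The main device
is to add jumps which violate the prescribed rates, and then to remove them from the
$Q$-matrix by routing them through ever shorter detours. In section~\ref{sect3} we
paste together a process from $Q$ alone, and give conditions under which every
$Q$-chain has to follow it. Theorem~\ref{thm:main} is deduced in
section~\ref{sect4}, and examples are discussed in section~\ref{sect5}. An appendix
contains the proof of a lemma on explosion times.

\section{Modifying a Chain without Changing its $Q$-Matrix}\label{sect2}

From now on $J\ne\emptyset$. In this section $P$ is a fixed $Q$-chain.

\subsection{Trajectories and resolvents}\label{ssect2i}
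We collect the standard facts about chains which will be used. They can be found
in~\cite[Chapter~III]{Wi79} and~\cite[Chapter~VI]{RoWi00}; for the resolvent formulae
see also~\cite{Ne61,An91,ChRe93}.

The Ray--Knight construction realizes $P$ as a normal, right continuous, strong Markov
process $X$ on a subset $E\supset I$ of a compact metric space, in which $X$ has left
limits. For $x\in E$ and $t>0$ one has $\PP_x(X_t\in I)=1$. The topology is generated
by functions of the form $R_\gl\varphi$ with $\varphi$ bounded. If stopping times
$T_n$ increase to $T<\infty$ and $X(T_n)\to a\in I$, then almost surely $X(T)=a$. From
a stable state $X$ begins with a run. We write $T_F=\inf\{t\ge0:X_t\in F\}$ and
$f_a(x)=\EE_x(e^{-T_a})$. Thus $f_a(x)<1$ for $x\ne a$, and by the strong Markov
property $f_a(x_n)\to1$ implies $x_n\to a$.

Indexed by the time spent in $a\in I$, the excursions $(w_t,\,t<\zeta)$ away from $a$
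form a Poisson point process, stopped at the first infinite excursion. Its intensity
is the Markovian measure
\begin{equation}\label{eq:exc}
    n_a=\sum_{j\ne a}q_{aj}\,\PP^a_j+n_a^\infty,
\end{equation}
where $\PP^a_j$ is the law of $X$ started in $j$ and killed at $T_a$. The measure
$n_a^\infty$ is carried by $\{w_0\notin I\setminus\{a\}\}$, and by $\{w_0\notin I\}$
if $a$ is stable. Its \emph{occupation law}
$\eta_\gl(j)=n_a^\infty(\int_0^\zeta e^{-\gl t}1_{\{w_t=j\}}\,dt)$ is an entrance law
for $R^a$ which comes from infinity. Moreover
\begin{equation}\label{eq:diag}
    r_{aa}(\gl)^{-1}-\gl=n_a(1-e^{-\gl\zeta})\uparrow q_a\qquad(\gl\uparrow\infty).
\end{equation}
We shall often use that $n_a(\zeta>1)<\infty$, and that the excursions which meet a
closed set not containing $a$ have finite measure. The latter holds because $X$ is
right continuous at time zero.

For finite $D\subset I$ the restriction of $R_\gl$ to $D\times D$ has an inverse
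$M^D_\gl$ with positive row sums and
\begin{equation}\label{eq:trace}
    M^D_\gl(a,b)=-n_a\bigl(e^{-\gl T_b};\,T_b=T_{D\setminus\{a\}}<\zeta\bigr),
    \qquad a\ne b.
\end{equation}
In particular, with $\Delta_{xy}=r_{xx}r_{yy}-r_{xy}r_{yx}$,
\begin{equation}\label{eq:off}
    r_{xy}(\gl)/\Delta_{xy}(\gl)\downarrow q_{xy}\qquad(\gl\uparrow\infty),\quad x\ne y.
\end{equation}

Suppose that $X$ is killed at a possibly randomized terminal time $U$, with resulting
resolvent $K$, and put $h_\gl=1-\gl K_\gl1$. Let $\PP_i(U>0)=1$, and let
$\rho_i<\infty$ be the rate of killing during the time spent in $i$. Then
$n_i(U\le\zeta)<\infty$, and the excursion formula gives
\begin{gather*}
    K_\gl(i,i)^{-1}=\gl+\rho_i+n_i\bigl(1-e^{-\gl\zeta}1_{\{U>\zeta\}}\bigr),\\
    h_\gl(i)=K_\gl(i,i)\bigl(\rho_i+n_i(e^{-\gl U};U\le\zeta)\bigr),\\
    K_\gl(i,j)=K_\gl(i,i)\,
        n_i\Bigl(\int_0^{U\wedge\zeta}e^{-\gl t}1_{\{w_t=j\}}\,dt\Bigr),\qquad j\ne i.
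\end{gather*}
Hence $q_i$ is replaced by $q_i+\rho_i$, and as $\gl\to\infty$
\begin{equation}\label{eq:kill}
    \gl^2K_\gl(i,j)\to n_i(w_0=j,\,U>0),\qquad \gl h_\gl(i)\to\rho_i+n_i(U=0).
\end{equation}

Conversely, let $K$ be any resolvent on $I$, let $h_\gl=1-\gl K_\gl1$, and let
$\eta\ne0$ be an entrance law for $K$. Then
\begin{equation}\label{eq:restart}
    K_\gl(i,j)+\frac{h_\gl(i)\,\eta_\gl(j)}{\gl\pair{\eta_\gl}{1}}
\end{equation}
is an honest resolvent. We use this classical formula in two situations. If $K$ is
standard, it defines a chain which follows the process of $K$ up to the lifetime of
the latter. If $K$ is a standard resolvent on $I\setminus\{a\}$, extended by zero, and
$\eta=\delta_a+\eta'$ with an entrance law $\eta'$ on $I\setminus\{a\}$, it defines a
chain for which $R^a=K$ and $n_a$ has the occupation law $\eta'$. Every chain is of
this second form. For an entrance law of a standard resolvent the inequality
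$(\gl-1)\eta_\gl(j)K_1(j,j)\le\eta_1(j)$ shows that $\gl\eta_\gl(j)$ stays bounded and
$\pair{\eta_\gl}{1}\to0$ as $\gl\to\infty$.

\subsection{Landing points and hubs}\label{ssect2ii}
We say that a run \emph{lands} in $X_\gs$. The following lemma is proved in
appendix~\ref{appA}.

\begin{lemma}\label{lem:land}
There is an $\cI$-measurable probability kernel $\kappa$ which, for every starting
point, is the conditional law of $X_\gs$ given an exploding run. It has the following
properties.
\begin{enumerate}
\item[(a)] If $A$ is immediate at $x\in E$, and $\kappa(\{y\})\ge\eps>0$ on $A$, then
$y=x$.
\item[(b)] Explosions of type $\Xi_b$ almost surely land in $b$.
\item[(c)] Let $\xi$ be an atom of $\cI$. Either there are almost surely only finitely
many explosions of type $\xi$ in bounded time intervals, or $\xi$ is immediate at some
$x\in E$. In the second case these explosions almost surely land in $x$, so that $x$
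is unique.
\end{enumerate}
\end{lemma}

For $a\in I$ and $b\in J\setminus\{a\}$ define
\[
    \pi^P_{ab}=n_a\bigl(e^{-T_b};\,T_b<\zeta,\text{ no state of $J\setminus\{a,b\}$
    is visited before }T_b\bigr).
\]
For different $b$ the events in this formula are disjoint. By~\eqref{eq:exc} and
lemma~\ref{lem:land}(b) we have $\pi_{ab}\le\pi^P_{ab}$ for $a\in J$. Therefore (B)
implies the condition
\begin{enumerate}
\item[(B$_P$)] \emph{There are a finite set $H\subset J$ and $\delta>0$ such that
$\max_{a\in H}\pi^P_{ab}\ge\delta$ for all $b\in J\setminus H$.}
\end{enumerate}
The elements of $H$ will be called \emph{hubs}. Under (B$_P$) we fix a partition of
$J\setminus H$ into sets $J_a$, $a\in H$, with $\pi^P_{ab}\ge\delta$ for $b\in J_a$.

\begin{lemma}\label{lem:hub}
Under \textup{(B$_P$)}, every sequence of distinct states of $J_a$ converges to $a$. In
particular, the sets $J\setminus\{c\}$, $c\in J\setminus H$, and
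$J\setminus(J_a\cup\{a\})$, $a\in H$, are compact.
\end{lemma}

\begin{proof}
By the strong Markov property under $n_a$,
\[
    \delta\sum_{b\in J_a}\bigl(1-f_a(b)\bigr)
    \le\sum_{b\in J_a}\pi^P_{ab}\bigl(1-f_a(b)\bigr)
    \le n_a(1-e^{-\zeta})<\infty.\qedhere
\]
\end{proof}

\subsection{Two elementary modifications}\label{ssect2iii}

\begin{lemma}\label{lem:entr}
If \textup{(A)} fails, there are infinitely many $Q$-chains. If \textup{(A)} holds,
then $E=I$, $n_i^\infty=0$ for all $i\in I$, and all rows of $Q$ are conservative.
\end{lemma}

\begin{proof}
Let $a\in J$, and let $\eta\ne0$ be an entrance law for $R^a$ which comes from
infinity. Write $R$ in the form~\eqref{eq:restart} with $K=R^a$ and the entrance law
$g_\gl=r_{a\,\cdot}(\gl)/r_{aa}(\gl)$, and replace $g$ by $g+s\eta$, $s>0$. Since
$\gl\eta_\gl(j)\to0$ and $\pair{\eta_\gl}{1}\to0$, the only entry of the $Q$-matrix
which can be affected is $q_a$. It can only increase, and it is infinite already.
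Different values of $s$ give different chains.

Now assume (A), and take $a\in J$. For $x\in E\setminus I$, right continuity shows
that $R^a_\gl(x,\cdot)$ is a non-zero entrance law coming from infinity. Hence $E=I$.
The other claims follow from the properties of $n_i^\infty$ listed
after~\eqref{eq:exc}, since $n_i$ has total mass $q_i$.
\end{proof}

For $A\in\cI$ let $U_A$ be the infimum of the times of explosions of type $A$. As $A$
is shift invariant, this is a terminal time. The next lemma is Doob's
construction~\cite{Do45} in the present setting.

\begin{lemma}\label{lem:redir}
Assume \textup{(A)}. If some non-null $A\in\cI$ is immediate at no state, there are
infinitely many $Q$-chains.
\end{lemma}

\begin{proof}
By Blumenthal's zero-one law, $\PP_i(U_A>0)=1$ for all $i$. Every excursion begins with
a jump into $I$, so that $n_i(U_A=0)=0$. Let $K$ be the resolvent of $X$ killed at
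$U_A$. By~\eqref{eq:kill} it has the $Q$-matrix $Q$, and $\gl h_\gl(i)\to0$. Therefore
\eqref{eq:restart} with $\eta_\gl=K_\gl(y,\cdot)$ defines a $Q$-chain for every
$y\in I$. These chains are distinct because $h\ne0$.
\end{proof}

\subsection{Removal of surplus rates}\label{ssect2iv}
Let $\cR$ be the set of all honest resolvents on $I$, standard or not. Enumerate $I$,
and equip $\cR$ with the metric
\[
    d(R,R')=\sum_i2^{-i}\,\|R_1(i,\cdot)-R'_1(i,\cdot)\|_{\ell^1}.
\]
The series $R_\gl=\sum_n(\mu-\gl)^nR_\mu^{n+1}$, $0<\gl<2\mu$, shows that convergence
of the rows in $\ell^1$ propagates from $\gl=1$ to all $\gl>0$. Hence $\cR$ is
complete, and each $r_{ij}(\gl)$ is a continuous function on $\cR$.

Call a chain \emph{admissible} if its $Q$-matrix $Q'$ has the same diagonal as $Q$ and
satisfies $q'_{xy}\ge q_{xy}$ for $x\ne y$. The difference $q'_{xy}-q_{xy}$ is its
\emph{surplus} at $(x,y)$.

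\begin{proposition}\label{prop:baire}
Let $\cA$ be a set of admissible chains, not all of which are $Q$-chains. Suppose that
for each pair $x\ne y$ the chains in $\cA$ without surplus at $(x,y)$ are dense in
$\cA$. Then there are infinitely many $Q$-chains.
\end{proposition}

\begin{proof}
Let $\bar\cA$ be the closure of $\cA$ in $\cR$. By~\eqref{eq:diag} and~\eqref{eq:off}
the inequalities
\begin{equation}\label{eq:closed}
    (\gl+q_i)\,r_{ii}(\gl)\ge1\quad(i\in S),\qquad
    r_{xy}(\gl)\ge q_{xy}\,\Delta_{xy}(\gl)\quad(x\ne y)
\end{equation}
hold on $\cA$, and hence on $\bar\cA$. For $i\in I$, $x\ne y$, $n\in\N$ and rational
$s<q_i$, consider the open subsets of $\bar\cA$ on which, for some $\gl$,
\[
    \gl r_{ii}(\gl)>1-\tfrac1n,\qquad
    (\gl+s)\,r_{ii}(\gl)<1,\qquad
    r_{xy}(\gl)<\bigl(q_{xy}+\tfrac1n\bigr)\Delta_{xy}(\gl),
\]
respectively. The sets of the first two kinds contain $\cA$, and those of the third
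kind are dense by hypothesis. By Baire's theorem the intersection of all of them is
dense in $\bar\cA$.

Take a resolvent in this intersection. Since
$\|\gl\delta_iR_\gl-\delta_i\|_{\ell^1}=2(1-\gl r_{ii}(\gl))$, its range is dense in
$\ell^1$. Thus it is standard, and it is the resolvent of a chain. By~\eqref{eq:diag},
\eqref{eq:off} and~\eqref{eq:closed} this is a $Q$-chain. So every element of $\cA$ is
a limit of $Q$-chains. One of these elements is not a $Q$-chain, and therefore the set
of $Q$-chains is not finite.
\end{proof}

\subsection{Detours through instantaneous states}\label{ssect2v}
We now replace a surplus jump from $x$ to $y$ by two surplus jumps through a rarely
used instantaneous state. Repetition of this step leads to passages through infinitely
many states in finite time, of the kind considered by L\'evy~\cite{Le51}. Rarely used
states also play an essential role in Williams' construction~\cite{Wi76}.

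\begin{proposition}\label{prop:relay}
If \textup{(B$_P$)} fails, there are infinitely many $Q$-chains.
\end{proposition}

\begin{proof}
For stable $a$ we have $\sum_b\pi^P_{ab}\le q_a<\infty$. Hence the failure of (B$_P$)
implies that for every finite $F\subset I$ and $\eps>0$ there is $b\in J\setminus F$
with $\pi^P_{ab}<\eps$ for all $a\in F$. By~\eqref{eq:trace} and dominated convergence
there is then a finite set $C\subset J\setminus F$ containing $b$ such that, with
$D=F\cup C$,
\begin{equation}\label{eq:screen}
    |M^D_1(a,b)|<\eps,\qquad a\in F.
\end{equation}

Consider the matrices $B$ with finitely many non-zero entries, all in rows belonging to
$J$, whose off-diagonal entries are non-negative and whose row sums vanish. Adding $B$
to the generator of $P$ on $\ell^1$ gives an admissible chain $R^B$ with $Q$-matrix
$Q+B$. Let $\cA$ be the set of these chains. If $B$ is supported in $D\times D$, then
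$R^B_1=R_1+R_1BR_1^B$ shows that the restriction of $R_1^B$ to $D\times D$ has the
inverse $M^D_1-B$.

We verify the density hypothesis of proposition~\ref{prop:baire}. Fix $B$ and $x\ne y$
with $B_{xy}>0$, and write $G=R^B_1$. Let $F$ be a finite set such that $B$ is
supported in $F\times F$, let $\eps>0$, and choose $b$, $C$, $D$ as above. Put
$M=M_1^D-B$. In block notation,
\[
    (G_{FF})^{-1}=M_{FF}+M_{FC}\,u,\qquad u=-(M_{CC})^{-1}M_{CF}.
\]
The matrix $u$ is substochastic, because $M$ has non-positive off-diagonal entries and
positive row sums. Choose a stochastic $C\times F$ matrix $v$ with
$v(b,\cdot)=\delta_y$ and $v(e,\cdot)\ge u(e,\cdot)$ for $e\ne b$.

Define $B_N$ by moving the rate $B_{xy}$ from the jump $x\to y$ to the jump $x\to b$,
and by adding jumps $e\to c$ at the rates $Nv(e,c)$, $e\in C$, $c\in F$. Then
$R^{B_N}\in\cA$ has no surplus at $(x,y)$. Write $G^N=R_1^{B_N}$. The Schur complement
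formula gives
\[
    \lim_{N\to\infty}(G^N_{FF})^{-1}=M_{FF}+M_{FC}\,v;
\]
here the two changes in row $x$ cancel because $v(b,\cdot)=\delta_y$. Now $M_{FC}\le0$
and $M(a,b)=M_1^D(a,b)$ for $a\in F$. By~\eqref{eq:screen} and the choice of $v$, all
entries of $M_{FC}(v-u)$ are less than $\eps$. So for large $N$ all entries of
\[
    G_{FF}-G^N_{FF}=G^N_{FF}\bigl((G^N_{FF})^{-1}-(G_{FF})^{-1}\bigr)G_{FF}
\]
are at most $\eps|F|$. Since $G$ and $G^N$ are stochastic, it follows that
\[
    \|G(i,\cdot)-G^N(i,\cdot)\|_{\ell^1}\le2\eps|F|^2+2\sum_{j\notin F}G(i,j),
    \qquad i\in F.
\]
Taking first $F$ large and then $\eps$ small, we make $d(R^B,R^{B_N})$ as small as we
please. Thus proposition~\ref{prop:baire} applies.
\end{proof}

\subsection{Detours through explosions}\label{ssect2vi}

\begin{lemma}\label{lem:nonhub}
Assume \textup{(A)} and \textup{(B$_P$)}, and that all explosions land in $J$. If the
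explosions of type $A$ land in $c\in J\setminus H$ and $\nu_c(A)<\infty$, then $A$ is
immediate at no state.
\end{lemma}

\begin{proof}
By lemma~\ref{lem:land}(a), $A$ can only be immediate at $c$. An excursion from $c$
with an explosion of type $A$ either meets the closed set $J\setminus\{c\}$, or it
consists of a jump followed by a single run of type $A$. Those of the first kind have
finite measure. Those of the second kind have measure at most
$e\,\nu_c(A)+n_c(\zeta>1)<\infty$.
\end{proof}

\begin{proposition}\label{prop:expl}
Assume \textup{(A)} and \textup{(B$_P$)}, and that every non-null $A\in\cI$ is
immediate at some state.
\begin{enumerate}
\item[(a)] The landing point of an explosion is almost surely an $\cI$-measurable
function with values in $J$, and on $\Xi_*$ it lies in $H$.
\item[(b)] If $\Xi_*$ is not a finite union of atoms, there are infinitely many
$Q$-chains.
\end{enumerate}
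\end{proposition}

\begin{proof}
(a) Recall that $E=I$. Let $y,y'\in I$, possibly equal, and $\eps>0$. If the set
$\{\kappa(\{y\})\ge\eps,\ \kappa(\{y'\})\ge\eps\}$ is non-null, it is immediate at a
state $x$. This state cannot be stable, and $y=y'=x$ by lemma~\ref{lem:land}(a). This
proves the first claim. The second follows from lemma~\ref{lem:nonhub}, because every
$\nu_c$ is $\gs$-finite on $\Xi_*$.

(b) By (a) there are a hub $a$ and disjoint non-null sets $A_1,A_2,\dotsc\subset\Xi_*$
whose explosions land in $a$. After shrinking them we may assume that
$\nu_a(A_k)<\infty$. For $P$, each $A_k$ is immediate at $a$. Let $\cA$ be the set of
admissible chains which have surplus only at pairs $(x,a)$ with $x\in J$, and which for
all but finitely many $k$ have the property
\begin{equation}\label{eq:star}
    \text{explosions of type $A_k$ land in $a$, and $A_k$ is not immediate at $a$.}
\end{equation}

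First we find an element of $\cA$ which is not a $Q$-chain. Enumerate
$J_a=\{c_1,c_2,\dotsc\}$. Kill $X$ at $T_a$, and also at a rate $\rho_{c_n}>0$ while it
is in $c_n$. By lemma~\ref{lem:hub}, the chain started in $c_n$ spends a positive time
there before it reaches $J\setminus\{c_n\}$. We can therefore take $\rho_{c_n}$ so
large that it reaches $J\setminus\{c_n\}$ before being killed in $c_n$ with probability
at most $2^{-n}/\pi^P_{ac_n}$. Since $J_a$ accumulates only at $a$, the killing time is
positive for every starting point other than $a$. Let $K$ be the resulting resolvent,
and let $P^1$ be the chain given by~\eqref{eq:restart} with
\[
    \eta_\gl=\delta_a+\sum_{j\ne a}q_{aj}K_\gl(j,\cdot).
\]
Its excursions from $a$ are those of $P$, cut off at the time of killing. By
\eqref{eq:kill} and $\sum_{j\ne a}q_{aj}=\infty$, it is admissible, with surplus
$\rho_{c_n}$ at $(c_n,a)$ and no other surplus.

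Each excursion of $P^1$ from $a$ begins with a jump and at most one run, whose length
we denote by $\gs$. The excursions with $\gs>1$, and those which meet
$J\setminus(J_a\cup\{a\})$, have finite measure. Among the others, those whose first
run is of type $A_k$ have measure at most $e\,\nu_a(A_k)$. Those which enter $J$ in some
$c_n$ and then reach $J\setminus\{c_n\}$ before being killed have measure at most
$e\sum_n2^{-n}$. The remaining ones contain no explosion of type $A_k$. Hence $P^1$
satisfies~\eqref{eq:star} for all $k$. In particular $P^1\ne P$, so that
$J_a\ne\emptyset$, and $P^1$ is an element of $\cA$ which is not a $Q$-chain.

Next let $P'\in\cA$ have surplus $s>0$ at $(x,a)$, and fix $k$ such
that~\eqref{eq:star} holds for $P'$. Mark each excursion from $x$ with $w_0=a$
independently with probability $s/q'_{xa}$. Let $U$ be the minimum of $U_{A_k}$ and the
starting time of the first marked excursion. Then $X_U=a$ on $\{U<\infty\}$, and
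$\PP_i(U>0)=1$ for all $i\in I$. Let $K$ now denote the resolvent of $P'$ killed at
$U$. By~\eqref{eq:kill} its $Q$-matrix is that of $P'$ with the surplus at $(x,a)$
removed, and $\gl h_\gl(i)$ is bounded as $\gl\to\infty$. The chain $P'$ is given
by~\eqref{eq:restart} with $\eta_\gl=K_\gl(a,\cdot)$.

By martingale convergence, $\EE_j(e^{-\gs};A_k)$ tends to one along almost every run of
type $A_k$. So there are stable states $j_n$ with
$\EE_{j_n}(e^{-\gs};A_k)\ge1-2^{-n}$, and hence $(K_11)(j_n)\le2^{-n}$. Let $P'_m$ be
given by~\eqref{eq:restart} with the entrance law
\[
    \eta^m_\gl=K_\gl(a,\cdot)+\sum_{n\ge m}K_\gl(j_n,\cdot).
\]
Then $P'_m\to P'$ as $m\to\infty$. For fixed $m$, Fatou's lemma gives
$\gl\pair{\eta^m_\gl}{1}\to\infty$ as $\gl\to\infty$, while $\gl h_\gl(i)$ and
$\gl\eta^m_\gl(j)$ stay bounded. Therefore $P'_m$ has the same $Q$-matrix as $K$.
Furthermore $P'_m$ follows $P'$ up to time $U$, so that it inherits~\eqref{eq:star} for
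every index other than $k$ for which $P'$ has this property. Thus $P'_m$ belongs to
$\cA$ and has no surplus at $(x,a)$. Proposition~\ref{prop:baire} concludes the proof.
\end{proof}

\section{Reconstruction of the Chain from its $Q$-Matrix}\label{sect3}

In this section we suppose that a $Q$-chain exists, and that
\begin{equation}\label{eq:stand}
\begin{minipage}{0.8\textwidth}
the stable rows of $Q$ are conservative, (B) holds, and $\Xi_*$ is a finite union of
atoms.
\end{minipage}
\end{equation}
From here on ``atom'' means an atom of $\Xi_*$. We fix $H$ as in (B), and choose the
sets $J_a$ such that $\pi_{ab}\ge\delta$ for $b\in J_a$. With this choice
lemma~\ref{lem:hub} holds for every $Q$-chain.

\subsection{Construction of the process $Y$}\label{ssect3i}
For $c\in J\setminus H$ let $m_c$ be the sum over $j\ne c$ of $q_{cj}$ times the law of
the run from $j$. For $j\in J$ this run is understood to have length zero and to end in
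$j$. Every run ends in a state of $J$, explodes in an atom, or has infinite length.
Comparison with the excursion measure of any $Q$-chain gives $m_c(1-e^{-\gs})<\infty$.
Together with lemma~\ref{lem:hub} and $\nu_c(\Xi_*)<\infty$, it also shows that the
runs which do not end in $c$ have finite $m_c$-measure.

The \emph{local process at $c$} is assembled from a Poisson point process of runs with
intensity $m_c$, indexed by the time spent in $c$. It is followed until the first run
which does not end in $c$ is completed.

We paste independent local processes together at their crossover times. This is the
piecing out method of~\cite{INW66}, in the form used in~\cite{KPS10} to join processes
living near the individual vertices of a graph. From a stable state the process $Y$
begins with a run, and from $c\in J\setminus H$ with the local process at $c$. Whenever
a piece ends in a state of $J\setminus H$, it is followed by a new local process at
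that state. The construction terminates, at a time $\tau\le\infty$, when a piece ends in
a hub or explodes in an atom, or when the crossover times accumulate.

On $\{\tau<\infty\}$ we say that $Y$ \emph{stops in} the hub or atom in question. In the
case of accumulation we say that $Y$ stops in $a\in H$ if the states at the crossover
times eventually belong to $J_a$. The process $Y$ lives on $I\setminus H$, and its law
depends on $Q$ only. Consider the condition
\begin{enumerate}
\item[(C$'$)] \emph{For every atom $\xi$ there is exactly one hub $a=a(\xi)$ with}
\begin{equation}\label{eq:claim}
    \sum_{j\notin H}q_{aj}\,\PP_j(Y\text{ stops in }\xi)=\infty.
\end{equation}
\end{enumerate}
Under (C$'$) we say that $Y$ \emph{ends in} the hub $a$ if it stops in $a$ or in an atom
$\xi$ with $a(\xi)=a$. Both for the run and for $Y$, let $e_c(j)$ denote the probability
of ending in $c$ when starting from $j$. An entrance law $\eta$ for the resolvent of
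either process \emph{returns to $c$} if
\[
    \sup_\gl\,\gl\pair{\eta_\gl}{1-e_c}<\infty.
\]
For the occupation law of a Markovian measure, this supremum is the mass of the paths
which do not end in $c$. Our last condition is
\begin{enumerate}
\item[(A$'$)] \emph{The run has no non-zero entrance law from infinity which returns to
a state of $J\setminus H$, and $Y$ has none which returns to a hub.}
\end{enumerate}

\subsection{Comparison of $Y$ with a $Q$-chain}\label{ssect3ii}
For a $Q$-chain $X$ let $W\subset E$ be the set of points at which some atom is
immediate. By lemma~\ref{lem:land}(c), $W$ is finite.

\begin{lemma}\label{lem:couple}
Suppose that $n_c^\infty$ is carried by $\{w_0\in W\}$ for every
$c\in J\setminus(H\cup W)$.
\begin{enumerate}
\item[(a)] If \eqref{eq:claim} holds for an atom $\xi$ and a hub $a$, then $\xi$ is
immediate at $a$.
\item[(b)] If every atom is immediate at a hub, then $X$ killed at $T_H$ has the law of
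$Y$. Moreover, $X(T_H)$ is the hub in which $Y$ stops or, if $Y$ stops in an atom, the
hub at which this atom is immediate.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the hitting time of $W\setminus H$ by $X$. We claim that $X$ and $Y$, started
in $j\notin H$, can be coupled so that they agree on $[0,\tau\wedge T)$. From a stable
state both perform the same run, and by lemma~\ref{lem:land}(b) a run which ends in $b$
lands in $b$. At $c\in J\setminus(H\cup W)$, the first term of~\eqref{eq:exc} provides a
Poisson point process of initial runs with intensity $m_c$. The excursions coming from
the second term start in $W\setminus I$, so that none of them begins before $T$. Thus up
to time $T$ the chain follows the local process at $c$. The claim follows from the
strong Markov property at the crossover times.

(a) The finite set $W\setminus H$ does not contain $a$, and hence
\[
    \sum_{j\notin H}q_{aj}\,\PP_j(T<\tau)\le n_a(T_{W\setminus H}<\zeta)<\infty.
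\]
In view of~\eqref{eq:claim}, the excursions from $a$ with an explosion of type $\xi$
have infinite measure. So $\xi$ is immediate at $a$.

(b) Now $W\subset H$, and $T=\infty$. It remains to identify $X_\tau$ on
$\{\tau<\infty\}$. If $\tau$ is the end of a run, this is done by lemma~\ref{lem:land}.
Otherwise the states at the crossover times converge, because $X$ has left limits. Two
consecutive ones are distinct. By lemma~\ref{lem:hub} their limit is a hub $a$, and they
eventually belong to $J_a$. Since the crossover times are stopping times which increase
to $\tau$, we get $X_\tau=a$.
\end{proof}

\begin{proposition}\label{prop:unique}
If \textup{(C$'$)} and \textup{(A$'$)} hold, there is only one $Q$-chain.
\end{proposition}

\begin{proof}
Let $X$ be any $Q$-chain. We first check the hypothesis of lemma~\ref{lem:couple}. Let
$c\in J\setminus(H\cup W)$, and let $n$ be the restriction of $n_c^\infty$ to
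$\{w_0\notin W\}$. The set $(J\setminus\{c\})\cup W$ is closed and contains neither $c$
nor $w_0$. Hence $n$-almost every excursion avoids $J\cup W$ on some interval
$(0,\eps)$. By lemma~\ref{lem:land}, the explosions which do not land in $J\cup W$ do
not accumulate. After decreasing $\eps$ there is thus no explosion in $(0,\eps)$.

At rational times in this interval the excursion is in $S$. Since the stable rows are
conservative, a run can only be terminated by an explosion or by a jump into $J$.
Consequently the excursion begins with a single run, defined on an interval $(0,\gs)$.
The occupation law of $n$ before $\gs$ is an entrance law for the run. It comes from
infinity, being dominated by that of $n_c^\infty$.

If the initial run does not end in $c$, then it has infinite length, or lands in
$(J\setminus\{c\})\cup W$, or explodes in an atom which is not immediate at $c$. Each of
these events has finite $n_c$-measure. So the entrance law returns to $c$, and (A$'$)
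gives $n=0$.

Lemma~\ref{lem:couple}(a) and (C$'$) now show that each atom $\xi$ is immediate at
$a(\xi)$. By part (b) of the lemma, $X$ killed at $T_H$ has the law of $Y$, and $X(T_H)$
is the hub in which $Y$ ends.

Next let $a\in H$. Under $n_a^\infty$ the excursions start outside $H\setminus\{a\}$,
so that they need a positive time to come back to $H$. Their occupation law up to this
time is an entrance law for $Y$ which comes from infinity. It returns to $a$, because the
excursions which are infinite or meet $H\setminus\{a\}$ have finite measure. By (A$'$),
$n_a^\infty=0$.

Therefore the law of $X$, started in $a$ and stopped upon reaching $H\setminus\{a\}$, is
determined by the rates $q_{aj}$ and the law of $Y$. The times of successive visits to
distinct hubs do not accumulate, since $H$ is finite and $X$ has left limits. By the
strong Markov property the law of $X$ is determined by $Q$.
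\end{proof}

\subsection{Extension of entrance laws}\label{ssect3iii}

\begin{lemma}\label{lem:ext}
Let $X$ be a $Q$-chain with $E=I$, and let $a\in J$. Let $K$ be the resolvent of $X$ on
$S$ killed at $U=\gs$, or, if $a\in H$, that of $X$ on $I\setminus H$ killed at $U=T_H$.
Put $g(j)=\PP_j(U<\infty,\,X_U\ne a)$. If $K$ has a non-zero entrance law $\eta$ from
infinity with $\sup_\gl\gl\pair{\eta_\gl}{g}<\infty$, then $R^a$ has a non-zero entrance
law from infinity.
\end{lemma}

\begin{proof}
For $y\ne a$ set $k_\gl(j,y)=\EE_j(e^{-\gl U};X_U=y)$. On the state space of $K$ we have
\[
    R^a_\gl=K_\gl+k_\gl R^a_\gl,\qquad k_\gl-k_\mu=(\mu-\gl)K_\gl k_\mu.
\]
Define the row vectors $\gamma(\gl,\mu)=(\mu-\gl)\,\eta_\gl k_\mu$. For all
$\gl,\mu,\theta>0$,
\begin{align*}
    \gamma(\gl,\theta)-\gamma(\mu,\theta)
    &=\bigl((\mu-\gl)\eta_\gl+(\theta-\mu)(\eta_\gl-\eta_\mu)\bigr)k_\theta\\
    &=(\mu-\gl)\,\eta_\gl\bigl(k_\theta+(\theta-\mu)K_\mu k_\theta\bigr)
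     =\gamma(\gl,\mu).
\end{align*}
In particular $\gamma(\gl,\theta)$ increases with $\theta$, and it equals
$-\gamma(\theta,\gl)=(\theta-\gl)\eta_\theta k_\gl$. For $\theta>\gl$ its total mass is
at most $\theta\pair{\eta_\theta}{g}$. Hence
$\phi_\gl=\lim_{\theta\to\infty}\gamma(\gl,\theta)$ is non-negative and summable,
$\phi_\gl-\phi_\mu=\gamma(\gl,\mu)$, and $\pair{\phi_\mu}{1}\to0$ as $\mu\to\infty$. For
$\hat\eta_\gl=\eta_\gl+\phi_\gl R^a_\gl$ we find
\[
    \hat\eta_\gl-\hat\eta_\mu
    =(\mu-\gl)\bigl(\eta_\gl K_\mu+\eta_\gl k_\mu R^a_\mu+\phi_\gl R^a_\gl R^a_\mu\bigr)
    =(\mu-\gl)\,\hat\eta_\gl R^a_\mu,
\]
and $\gl\hat\eta_\gl(j)\le\gl\eta_\gl(j)+\pair{\phi_\gl}{1}\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect4}

Suppose first that there are only finitely many $Q$-chains. Then (A) holds by
lemma~\ref{lem:entr}, and (B$_P$) by proposition~\ref{prop:relay}. By
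lemma~\ref{lem:redir} every non-null $A\in\cI$ is immediate at some state, and
proposition~\ref{prop:expl}(b) yields (C). Every excursion begins with a jump. By
proposition~\ref{prop:expl}(a), every run of finite length lands in $J$, and those
exploding in $\Xi_*$ land in $H$. Consequently $\pi^P_{ab}=\pi_{ab}$ for $a\in H$ and
$b\in J\setminus H$, which proves (B).

Conversely, assume (A), (B) and (C). By lemma~\ref{lem:entr} we have $E=I$, all measures
$n_i^\infty$ vanish, and \eqref{eq:stand} holds. We verify (C$'$) and (A$'$).

Let $\xi$ be an atom. It is immediate at some state $a$, which must be instantaneous, and
its explosions land in $a$. Thus all explosions land in $J$. Since $\nu_a(\xi)<\infty$,
lemma~\ref{lem:nonhub} shows that $a\in H$. Hence both parts of lemma~\ref{lem:couple}
apply. The excursions from $a$ with an explosion of type $\xi$ have infinite measure, and
those which meet $H\setminus\{a\}$ have finite measure. An excursion which avoids
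$H\setminus\{a\}$ consists of a jump followed by a copy of $Y$, and it has an explosion of
type $\xi$ only if this copy stops in $\xi$. This proves~\eqref{eq:claim}. By
lemmas~\ref{lem:couple}(a) and~\ref{lem:land}(c), it holds for no other hub. So (C$'$) is
satisfied, and $X(T_H)$ is the hub in which $Y$ ends.

An entrance law violating (A$'$) would therefore satisfy the hypothesis of
lemma~\ref{lem:ext}, in contradiction to (A). Hence (A$'$) holds, and
proposition~\ref{prop:unique} shows that $P$ is the only $Q$-chain. This proves the
theorem.

Since uniqueness implies (A), (B) and (C), the same argument gives the

\begin{corollary}\label{cor:Q}
Let $Q$ have an instantaneous state, and suppose that a $Q$-chain exists. It is unique if
and only if $Q$ satisfies \eqref{eq:stand}, \textup{(C$'$)} and \textup{(A$'$)}. Any set
$H$ as in \textup{(B)} may be used in these conditions.
\end{corollary}

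\section{Discussion of Examples}\label{sect5}

Lemmas~\ref{lem:hub} and~\ref{lem:entr} give an obstruction which can be read off from the
entries of $Q$. If the $Q$-chain is unique, then all rows are conservative, and
\begin{equation}\label{eq:obstr}
    \sum_{b\in J\setminus\{c\}}q_{cb}<\infty\qquad\text{for all but finitely many }c\in J.
\end{equation}
In particular, a chain with only finitely many stable states is never determined by its
$Q$-matrix.

Let $I$ be the tree of words over $\N$ of length at most $d$. Words of length less than
$d$ are instantaneous, and they jump to each of their children at rate one. A word $u$
other than the root jumps to its parent at a rate $\beta_u>0$, and $q_u=\beta_u$ if $u$ is
a leaf. Define $t_u=(1+\sum_nt_{un})/\beta_u$ recursively, the sum being empty for leaves.
Assume that $\sum_nt_{un}<\infty$ for every word $u$ of length less than $d$. A $Q$-chain
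is then obtained by applying~\eqref{eq:restart} level by level, each time followed by
killing at the rate $\beta_u$ unless $u$ is the root. The case $d=1$ is Kolmogorov's
example.

For $d\le2$ the chain is unique. Indeed, there are no explosions, and (B) holds with the
root as the only hub. The resolvent of the run is diagonal, so that it has no entrance law
from infinity. This settles $d=1$. For $d=2$ the resolvent of $Y$ splits into blocks, each
consisting of a word $b$ of length one and its children. Let $\eta$ be an entrance law from
infinity for the resolvent $K$ of one block, and let $j$ be a child of $b$. For the other
children $i$ we have $K_\mu(i,j)=\beta_i(\mu+\beta_i)^{-1}K_\mu(b,j)$. Multiplying the
entrance law equation at $j$ by $\mu$ and letting $\mu\to\infty$, we get
$(\gl+\beta_j)\eta_\gl(j)=\eta_\gl(b)$. Hence $\eta_\gl=\alpha_\gl K_\gl(b,\cdot)$. The
entrance law equation forces $\alpha_\gl$ to be constant, and this constant is
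$\lim_\gl\gl\eta_\gl(b)=0$. So (A$'$) holds.

For $d\ge3$ condition~\eqref{eq:obstr} fails, and there are infinitely many $Q$-chains. The
same conclusion holds for a disjoint union of infinitely many copies of Kolmogorov's
example, for which $\pi=0$.

Finally we show that $\Xi_*$ need not be null in the case of uniqueness, and that the
finiteness requirement in (C) cannot be dropped. Take $d=2$, and adjoin rays of stable
states $(k,m)$, $m\in\N$, where $k$ ranges over a non-empty countable set $\Lambda$. The
state $(k,m)$ jumps to $(k,m+1)$ at the rate $2^m$. Let the word $n$ of length one jump to
$(k(n),n)$ instead of the root, where $k:\N\to\Lambda$ takes every value infinitely often.
Sending all explosions to the root by means of~\eqref{eq:restart} gives a $Q$-chain. Each
ray defines one atom of $\Xi_*$, which is immediate at the root, and (B) holds as before.

If $\Lambda$ is finite, then (C$'$) holds. An entrance law from infinity for the run or
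for $Y$ vanishes on the blocks by the argument above. It then vanishes on the rays, because
its restriction to an initial segment of a ray is an entrance law for a process with
finitely many states. Thus (A$'$) holds as well. We conclude that this chain is determined
by its $Q$-matrix if and only if the number of rays is finite.

\appendix
\section{On the Explosion Times}\label{appA}

\begin{proof}[Proof of Lemma~\ref{lem:land}]
Let $\gs_n$ be the jump times of a run. For a continuous function $\varphi$ on the
compactification put
\[
    g_\varphi(j)=\EE_j\bigl(e^{-\gs}\varphi(X_\gs);\text{ the run explodes}\bigr),
    \qquad j\in S.
\]
The Markov property at $\gs_n$ and martingale convergence show that, on explosion,
$g_\varphi(X(\gs_n))$ converges to the conditional expectation of $\varphi(X_\gs)$ given
the run. The limit is shift invariant. Letting $\varphi$ range over a countable dense set,
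we obtain the kernel $\kappa$.

Fix $A\in\cI$ and $n\in\N$. Consider the times $r\in2^{-n}\N_0$ such that $X_r\in S$, the
run started at time $r$ is of type $A$, and no earlier point of this grid belongs to the
same run. Let $U^n_1<U^n_2<\dotsb$ be the times at which these runs explode. They are
stopping times, and $U_1^n$ decreases to $U_A$. Every explosion of type $A$ is among them
for all large $n$. The last requirement on $r$, and the number of such runs completed by
time $r$, are determined by the trajectory up to $r$. The Markov property at the grid
points therefore shows that, given the trajectory before $U^n_k$, the law of $X(U^n_k)$ is
$\kappa$ evaluated at the run which has just exploded.

(a) We have
\[
    \EE_x\bigl(e^{-U_1^n};X(U_1^n)=y\bigr)\ge\eps\,\EE_x(e^{-U_1^n})\to\eps.
\]
On the other hand $X(U_1^n)\to x$ almost surely. Hence $y=x$.

(b) By~\eqref{eq:exc} and the strong Markov property at $\gs$,
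\[
    \int\kappa(1-f_b)\,d\nu_b\le n_b(1-e^{-\zeta})<\infty.
\]
Since $\nu_b$ is infinite on all non-null subsets of $\Xi_b$, the integrand vanishes almost
everywhere on $\Xi_b$. As $f_b<1$ off $b$, this means that $\kappa=\delta_b$ there.

(c) On the atom $\xi$ the kernel $\kappa$ is almost everywhere equal to a fixed law $\mu$.
Put $\vartheta=\EE_\mu(e^{-U_\xi})$. If $\vartheta<1$, the strong Markov property gives
$\EE_x(\sum_ke^{-U^n_k})\le(1-\vartheta)^{-1}$ for all $x$ and $n$. Letting $n\to\infty$ we
get the first alternative. If $\vartheta=1$, then $\xi$ is immediate at $\mu$-almost every
point. For any $x$ at which $\xi$ is immediate, let $n\to\infty$ in
\[
    \EE_x\bigl(e^{-U^n_1}\varphi(X(U^n_1))\bigr)=\EE_x(e^{-U^n_1})\,\mu(\varphi).
\]
This gives $\varphi(x)=\mu(\varphi)$ for all continuous $\varphi$, that is,
$\mu=\delta_x$.
\end{proof}

\end{document}
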